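\documentclass[a4paper]{article}

\usepackage{amsfonts, amssymb, amsthm, amsmath, esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\loc}{\mathrm{loc}}
\let\div\relax\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\set}[2]{\left\{ #1 \colon #2 \right\}}
\newcommand{\restr}{\,\llcorner\,}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Optimal divergence free extensions exist and are unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We minimise the $L^\infty$-norm among divergence free vector fields on a domain in $\R^n$ with prescribed flux through the boundary. For $n = 2$, this leads to $\infty$-harmonic functions. For $n \ge 3$, the problem was proposed by Moser as the dual of the inverse mean curvature flow. In every dimension and for all bounded data, we prove that
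\begin{itemize}
\item there is exactly one field that is tight in the sense of Sheffield and Smart, and it is an absolute minimiser,
\item the $L^p$-minimisers converge strongly to it as $p \to \infty$, without passing to a subsequence, and
\item its length belongs to $W^{1, 2}_\loc$, it solves Moser's equation almost everywhere, and it gives a weak inverse mean curvature flow wherever it has an orientation and stays away from zero.
\end{itemize}
The proofs rest on a geometric notion of weak solutions, which turns out to be equivalent to tightness.
\end{abstract}

\section{Introduction}

Let $\Omega \subseteq \R^n$ be a bounded, connected Lipschitz domain, where $n \ge 2$. We write $\V$ for the space of all $V \in L^\infty(\Omega; \R^n)$ with $\div V = 0$. Such a field has a normal trace $g \in L^\infty(\partial \Omega)$, characterised by
\begin{equation} \label{eqn:flux}
\int_\Omega V \cdot \nabla f \, dx = \int_{\partial \Omega} g f \, d\Ha^{n - 1} \quad \text{for all } f \in C^\infty(\overline{\Omega}).
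\end{equation}
Let $\V_g$ be the set of fields in $\V$ with normal trace $g$. If $g \in L^\infty(\partial \Omega)$ has mean zero, then $\V_g$ contains a field with $\|V\|_{L^\infty} \le C \|g\|_{L^\infty}$, by the trace and Poincar\'e inequalities in $W^{1, 1}(\Omega)$ and the Hahn--Banach theorem. Minimising $\|V\|_{L^\infty(\Omega)}$ in $\V_g$ is the continuous maximal flow problem \cite{Strang}. It usually has many solutions, and we ask whether one of them is the best.

If $n = 2$ and $\Omega$ is simply connected, then $V = \nabla^\perp u$ for a function $u$ with prescribed boundary values, and this is Aronsson's problem of optimal Lipschitz extensions \cite{Aronsson}. Here the answer is classical. Limits of $p$-harmonic functions minimise the $L^\infty$-norm of the gradient on every subdomain \cite{BDM}, and by Jensen's theorem \cite{Jensen}, there is only one function $u_\infty$ with this property. Koch, Zhang, and Zhou \cite{KZZ} proved that $|\nabla u_\infty| \in W_\loc^{1, 2}(\Omega)$. Moser \cite{Moser:22} showed, under an orientation condition, that $w = -\log |\nabla u_\infty|$ is a weak solution of
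\begin{equation} \label{eqn:imcf}
\div\left(\frac{\nabla w}{|\nabla w|}\right) = |\nabla w|,
\end{equation}
the level set equation of the inverse mean curvature flow \cite{HI}. Xu \cite{Xu} has since developed this connection into a structure theory, which gives the optimal regularity $u_\infty \in C^{1, 1/3}_\loc(\Omega)$ in the plane.

For $n \ge 3$, Moser \cite{Moser:22} observed that the problem dual to \eqref{eqn:imcf} is to minimise $\|d^* u\|_{L^\infty}$ among $2$-forms $u$, or $\|\curl u\|_{L^\infty}$ if $n = 3$. In terms of $V = d^* u$, this is the problem stated above. He derived the equation
\begin{equation} \label{eqn:Moser}
\nabla |V|^2 \wedge V = 0
\end{equation}
formally and checked that its non-degenerate classical solutions give rise to \eqref{eqn:imcf}, leaving the rest of the theory open. Backus \cite{Backus} studied the corresponding problem on closed manifolds. He showed that subsequential limits of $L^p$-minimisers minimise the $L^\infty$-norm and calibrate a lamination by minimal hypersurfaces. This describes the set where $|V|$ is maximal, as do the results of \cite{KM, Moser:26} for the related problem of vector-valued maps. In order to single out one field, however, we must control all the lower values of $|V|$ as well. The planar theory does this by truncating $u$ and by using the comparison principle. Neither makes sense for a $2$-form.

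We use the following notions of optimality.

\begin{definition} \label{def:tight}
Let $V \in \V_g$.
\begin{enumerate}
\item $V$ is an \emph{absolute minimiser} if $\|V\|_{L^\infty(U)} \le \|V'\|_{L^\infty(U)}$ for every open set $U \subseteq \Omega$ and every $V' \in \V_g$ with $V' = V$ almost everywhere in $\Omega \setminus U$.
\item $V$ is \emph{tight} if for every $\lambda \ge 0$, every $V' \in \V_g$ with $|V'| \le \max\{|V|, \lambda\}$ almost everywhere satisfies $V' = V$ almost everywhere in $\{|V| > \lambda\}$.
\end{enumerate}
\end{definition}

Because the Euclidean norm is strictly convex, tightness means that we cannot decrease $|V|$ above some level at the sole expense of an increase below that level. This is the condition that Sheffield and Smart \cite{SS} introduced for vector-valued Lipschitz maps. They proved existence and uniqueness on finite graphs, and they showed that uniqueness can fail on infinite ones. Tight fields are absolute minimisers, as the choice $\lambda = \|V'\|_{L^\infty(U)}$ shows. The competitors here include $V + d^* \phi$ for all Lipschitz $2$-forms $\phi$ vanishing outside $U$.

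For $p \in [2, \infty)$, let $V_p$ denote the unique minimiser of $\|V\|_{L^p(\Omega)}$ among all $V \in L^p(\Omega; \R^n)$ satisfying \eqref{eqn:flux}. Our main result is the counterpart of the existence theorem of \cite{BDM} and of Jensen's uniqueness theorem.

\begin{theorem} \label{thm:main}
For every $g \in L^\infty(\partial \Omega)$ with mean zero, there exists exactly one tight field $V_\infty \in \V_g$. In particular, there is an absolute minimiser in $\V_g$. Moreover, the following holds for every $m \in [1, \infty)$.
\begin{enumerate}
\item \label{itm:convergence} $V_p \to V_\infty$ strongly in $L^m(\Omega; \R^n)$ as $p \to \infty$.
\item \label{itm:stability} If $g_k \in L^\infty(\partial \Omega)$ have mean zero and converge weakly* to $g$, then the tight fields in $\V_{g_k}$ converge to $V_\infty$ strongly in $L^m(\Omega; \R^n)$.
\end{enumerate}
\end{theorem}

The proof requires a weak formulation of \eqref{eqn:Moser}. It is not enough to impose the equation almost everywhere: in the unit disk, both $0$ and $x^\perp/|x|$ satisfy it with $g = 0$. We therefore look at its geometric content. If $V \in \V$ is a classical solution with $V \neq 0$ and $\nabla |V| \neq 0$, then each level set $\{|V| = t\}$ separates $\Omega$, and $V$ crosses it with flux density $t$. We keep this property in the form of an inequality. Let
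\[
\rho_V(x) = \lim_{r \searrow 0} \|V\|_{L^\infty(B_r(x))}.
\]
This function is upper semicontinuous, and $|V| \le \rho_V$ almost everywhere.

\begin{definition} \label{def:weak}
Let $V \in \V$ and $t > 0$. A \emph{$t$-front} of $V$ is a set $E$ of locally finite perimeter in $\Omega$ such that
\[
\div(\chi_E V) \ge t |D\chi_E|
\]
in $\Omega$. Its \emph{boundary} $\partial E$ is the support of $|D\chi_E|$ in $\Omega$. We call $V$ a \emph{weak solution of \eqref{eqn:Moser}} if every $x \in \Omega$ with $\rho_V(x) > 0$ lies on the boundary of a $\rho_V(x)$-front of $V$.
\end{definition}

The classical solutions just described are weak solutions. For $n = 2$, the boundary of a $t$-front consists of curves along which $u$ grows at rate at least $t$, so Definition \ref{def:weak} is a version of the increasing slope property of $\infty$-harmonic functions \cite{Crandall}.

\begin{theorem} \label{thm:equivalence}
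A field $V \in \V$ is tight if, and only if, it is a weak solution of \eqref{eqn:Moser}. If $n \ge 3$ and $V$ is continuous in $\Omega$, then both conditions are equivalent to $V$ being an absolute minimiser.
\end{theorem}

Thus any continuous absolute minimiser coincides with $V_\infty$. We do not know whether there can be other, discontinuous absolute minimisers. Continuity cannot be required of $V_\infty$ in general: the unit normal of the minimal foliation of $\R^8$ around the Simons cone \cite{BDG} is a discontinuous weak solution.

Finally, we extend the estimate of Koch, Zhang, and Zhou for $|\nabla u_\infty|$, and Moser's connection with \eqref{eqn:imcf}, to all dimensions. As in \cite{Moser:22}, a function $w \in W_\loc^{1, 1}$ is a weak solution of \eqref{eqn:imcf} if there is a vector field $F$ with $|F| \le 1$ and $\div F = F \cdot \nabla w = |\nabla w|$.

\begin{theorem} \label{thm:imcf}
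Let $V \in \V$ be tight. Then $|V| \in W_\loc^{1, 2}(\Omega)$, with
\begin{equation} \label{eqn:Sobolev}
\int_\Omega \zeta \bigl|\nabla |V|\bigr|^2 \, dx \le \int_\Omega D^2 \zeta(V, V) \, dx
\end{equation}
for all $\zeta \in C_0^\infty(\Omega)$ with $\zeta \ge 0$, and \eqref{eqn:Moser} holds almost everywhere. If $U \subseteq \Omega$ is an open set where $|V|$ is bounded away from $0$ and $V \cdot \nabla |V|$ does not change sign, then $w = -\log |V|$ is a weak solution of \eqref{eqn:imcf} in $U$.
\end{theorem}

The sign condition plays the role of the orientation in \cite{Moser:22}. Aronsson's function $|x_1|^{4/3} - |x_2|^{4/3}$ shows that it is needed even in the plane.

We now describe the ideas behind the proofs. Let $q = p/(p - 1)$. The Euler--Lagrange equation for $V_p$ says that $|V_p|^{p - 2} V_p$ annihilates all fields in $L^p$ that annihilate gradients. Hence there is $v_p \in W^{1, q}(\Omega)$ with
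\begin{equation} \label{eqn:conjugate}
\nabla v_p = |V_p|^{p - 2} V_p, \qquad V_p = |\nabla v_p|^{q - 2} \nabla v_p,
\end{equation}
and $v_p$ is $q$-harmonic. Fronts arise as limits of superlevel sets of $v_p$. A single normalisation of $v_p$ detects only the largest value of $|V|$, because $|\nabla v_p| = |V_p|^{p - 1}$. We therefore truncate $v_p$ between two of its quantiles in a small ball and normalise afterwards. The difficulty is to show that these quantiles are far enough apart, with a precision that is exponential in $p$. This follows from an estimate for the power $2/p$ of a truncation of $v_p$, which is uniform as $q \to 1$. It is related to the logarithmic transformation used in \cite{Moser:07, Moser:22}.

Uniqueness would be easy on a finite network. There we could consider the highest level at which two solutions $V$ and $V'$ differ and compare their fluxes through a front at that level. In the continuum, no such level need exist. Instead, we arrange the fronts of $\pm V$ and $\pm V'$ into two nested families, with levels spaced $\epsilon$ apart, and we consider the set where one family is more than $j$ steps ahead of the other. On the boundary of this set, the flux density of $V - V'$ is at least $-(j + 1) \epsilon$. The perimeter may be of order $1/\epsilon$, so this is a borderline estimate, but a good choice of $j$ gains a logarithm. It follows that the flux of $V - V'$ through certain fronts has a sign, and a blow-up shows that this is incompatible with $V \neq V'$.

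In Section \ref{sct:reduction}, we reduce the theorems to three propositions and an estimate for $V_p$. Section \ref{sct:estimates} treats the approximation, and Section \ref{sct:comparison} contains the uniqueness argument. In Section \ref{sct:minimisers}, we construct fronts from the variational conditions of Definition \ref{def:tight}.

\section{Reduction to statements about fronts} \label{sct:reduction}

We use the standard theory of sets of finite perimeter \cite{Maggi}. Let $D \subseteq \R^n$ be open, let $X \in L^\infty(D; \R^n)$ be divergence free, and let $E$ have locally finite perimeter in $D$. We write $\partial^* E$ for the reduced boundary in $D$ and $\nu_E$ for the \emph{inner} normal. By the results of Anzellotti \cite{Anzellotti}, there is a function $X \cdot \nu_E$ on $\partial^* E$, depending linearly on $X$, such that
\begin{equation} \label{eqn:trace}
\div(\chi_E X) = (X \cdot \nu_E) \, \Ha^{n - 1} \restr \partial^* E, \qquad |X \cdot \nu_E| \le \rho_X.
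\end{equation}
Thus $E$ is a $t$-front if, and only if, $X \cdot \nu_E \ge t$ at $\Ha^{n - 1}$-almost every point of $\partial^* E$. If $D = \Omega$, $X \in \V_g$, and $E$ has finite perimeter in $\Omega$, then
\begin{equation} \label{eqn:Green}
\int_{\partial^* E} X \cdot \nu_E \, d\Ha^{n - 1} = \int_{\partial \Omega} g \chi_E \, d\Ha^{n - 1},
\end{equation}
where $\chi_E$ on the right is the trace.

The function $X \cdot \nu_E$ is local: for two sets $E$ and $F$, we have $X \cdot \nu_F = \pm X \cdot \nu_E$ at $\Ha^{n - 1}$-almost every point where $\nu_F = \pm \nu_E$. Indeed, let $\zeta$ be a radial test function with integral $1$ over hyperplanes through $0$. Then
\[
(X \cdot \nu_E)(x) = -\lim_{r \searrow 0} r^{-n} \int_E X(y) \cdot \nabla \zeta\left(\frac{y - x}{r}\right) dy
\]
for almost every $x \in \partial^* E$. This limit does not change if we replace $E$ by its tangent half-space, and it changes sign if we pass to the complement.

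\begin{lemma} \label{lem:fronts}
Suppose that $|X| \le L$ and $t > 0$. Let $E$ be a $t$-front of $X$ in $D$.
\begin{enumerate}
\item \label{itm:lattice} The complement of $E$ is a $t$-front of $-X$, and the union of two $t$-fronts of $X$ is a $t$-front of $X$. Moreover, $\partial E \subseteq \{\rho_X \ge t\}$.
\item \label{itm:density} There exists $c = c(n, L/t) > 0$ such that $|B_r(x) \cap E| \ge cr^n$ and $|B_r(x) \setminus E| \ge cr^n$ whenever $x \in \partial E$ and $B_r(x) \subseteq D$.
\item \label{itm:compact} Let $X_k$ be divergence free fields converging weakly* to $X$, and let $E_k$ be $t_k$-fronts of $X_k$ with $t_k \to t$. Then a subsequence converges in $L_\loc^1(D)$ to a $t$-front $E_\infty$ of $X$. If $x_k \in \partial E_k$ and $x_k \to x \in D$, then $x \in \partial E_\infty$.
\item \label{itm:perimeter} If $D = \Omega$, then $|D\chi_E|(\Omega) \le C(\Omega) L/t$.
\item \label{itm:constant} If $D = \R^n$ and $X \equiv \xi$ with $|\xi| \le t$, then either $\partial E = \emptyset$, or $|\xi| = t$ and $E$ is a half-space with inner normal $\xi/t$.
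\end{enumerate}
\end{lemma}

\begin{proof}
At almost every point of $\partial^* (E \cup F)$, the normal coincides with $\nu_E$ or $\nu_F$. Hence \ref{itm:lattice} follows from locality, from \eqref{eqn:trace}, and from the fact that $\{\rho_X \ge t\}$ is closed in $D$.

Let $\theta(r) = |B_r(x) \cap E|$. Testing with radial functions, we find that
\begin{equation} \label{eqn:quasiminimal}
t |D\chi_E|(B_r(x)) \le \div(\chi_E X)(B_r(x)) \le L \theta'(r)
\end{equation}
for almost every $r$. The isoperimetric inequality for $B_r(x) \cap E$ now gives $\theta^{1 - 1/n} \le C(n) (1 + L/t) \theta'$. If $x \in \partial E$, then $\theta > 0$, and we can integrate this. The same applies to the complement, so we have \ref{itm:density}.

Inequality \eqref{eqn:quasiminimal} also bounds the perimeter locally, which gives the subsequence in \ref{itm:compact}. The defining inequality of a front passes to the limit by lower semicontinuity, and the last claim in \ref{itm:compact} follows from \ref{itm:density}. For \ref{itm:perimeter}, we test with cut-off functions that increase to $1$ in $\Omega$ and have gradients bounded in $L^1(\Omega)$. In \ref{itm:constant}, the inequality $\xi \cdot \nu_E \ge t$ forces $\nu_E = \xi/t$.
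\end{proof}

From now on, we identify a front $E$ with the support of the measure $\chi_E \, dx$ in $D$. By \ref{itm:density}, this changes $E$ by a null set only. Then $E$ is closed in $D$ with topological boundary $\partial E$, and $\Ha^{n - 1}(\partial E \setminus \partial^* E) = 0$ by Federer's theorem. In the situation of \ref{itm:compact}, statement \ref{itm:density} also shows that any compact subset of $D \setminus E_\infty$ is disjoint from $E_k$ for large $k$ in the subsequence.

The first proposition is the source of both uniqueness and tightness.

\begin{proposition} \label{prp:comparison}
Let $V, V' \in \V_g$ and $\lambda \ge 0$. Set $\mu = \max\{\rho_V, \rho_{V'}\}$. Suppose that every $x \in \Omega$ with $\mu(x) > \lambda$ lies on the boundary of a $\mu(x)$-front of $V$ or of $V'$. Then $V = V'$ almost everywhere in $\{\mu > \lambda\}$.
\end{proposition}

The other two provide fronts. Suppose that $X_k \rightharpoonup V$ weakly in $L^4(\Omega; \R^n)$, where $V \in \V$. We say that the sequence \emph{generates fronts} if the following holds: whenever $B' \Subset B \Subset \Omega$ are concentric balls and $t > 0$ satisfies
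\[
t^2 < \limsup_{k \to \infty} \fint_{B'} |X_k|^2 \, dx,
\]
there is a $t$-front of $V$ whose boundary meets $B$.

\begin{proposition} \label{prp:approximation}
If $p_k \to \infty$ and $V_{p_k} \rightharpoonup V$ weakly in $L^4(\Omega; \R^n)$, then $V \in \V_g$ and the sequence generates fronts.
\end{proposition}

\begin{proposition} \label{prp:minimisers}
Let $V \in \V$. Suppose that $V$ is tight, or that $n \ge 3$ and $V$ is a continuous absolute minimiser. Then $V$ is a weak solution of \eqref{eqn:Moser}.
\end{proposition}

Before proving these statements, we derive the theorems from them.

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
Let $V \in \V_g$ be a weak solution, and let $V' \in \V_g$ with $|V'| \le \max\{|V|, \lambda\}$. Then $\rho_{V'} \le \max\{\rho_V, \lambda\}$. In the notation of Proposition \ref{prp:comparison}, we therefore have $\mu = \rho_V$ in $\{\mu > \lambda\}$. Hence $V' = V$ almost everywhere in $\{\rho_V > \lambda\}$, and $V$ is tight. We already know that tight fields are absolute minimisers. The remaining implications are in Proposition \ref{prp:minimisers}.
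\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Two tight fields in $\V_g$ are weak solutions, so they coincide by Proposition \ref{prp:comparison} with $\lambda = 0$.

Next we show that if $X_k \rightharpoonup V$ generates fronts, then $V$ is a weak solution and $X_k \to V$ strongly in $L^2$. Let $0 < t < \rho_V(x)$. Any neighbourhood of $x$ contains a Lebesgue point of $V$ where $|V| > t$. For small balls $B'$ about this point,
\[
t^2 < \fint_{B'} |V|^2 \, dx \le \liminf_{k \to \infty} \fint_{B'} |X_k|^2 \, dx.
\]
So there are $t$-fronts with boundary points arbitrarily close to $x$. Letting $t \nearrow \rho_V(x)$ and using Lemma \ref{lem:fronts}\ref{itm:compact}, we see that $V$ is a weak solution.

If $x$ is a Lebesgue point of $V$ with $\rho_V(x) > 0$, we blow up a $\rho_V(x)$-front through $x$. Parts \ref{itm:compact} and \ref{itm:constant} of the lemma give $|V(x)| = \rho_V(x)$. Thus $|V| = \rho_V$ almost everywhere. Now let $\sigma$ be a weak $L^2$-limit of a subsequence of $|X_k|^2$. By Lemma \ref{lem:fronts}\ref{itm:lattice}, we have $\fint_{B'} \sigma \, dx \le \sup_B \rho_V^2$ for all balls as above. Hence $\sigma \le \rho_V^2 = |V|^2$ almost everywhere. It follows that $\limsup_{k \to \infty} \|X_k\|_{L^2} \le \|V\|_{L^2}$, and the convergence is strong.

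Comparing $V_p$ with a fixed element of $\V_g$, we see that $\|V_p\|_{L^p}$ is bounded. So any sequence $p_k \to \infty$ has a subsequence to which Proposition \ref{prp:approximation} applies. Its limit is a weak solution, hence tight. This proves existence. By uniqueness, the whole family converges to $V_\infty$ in $L^2$, and \ref{itm:convergence} follows by interpolation.

For \ref{itm:stability}, let $X_k \in \V_{g_k}$ be the tight fields. They minimise the $L^\infty$-norm, so they are uniformly bounded. Consider a subsequence with a weak* limit $V$, which belongs to $\V_g$. If $t^2 < \fint_{B'} |X_k|^2 \, dx$, then $X_k$ has a $t$-front whose boundary meets $B'$. By Lemma \ref{lem:fronts}\ref{itm:compact}, the subsequence generates fronts, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imcf}]
By Theorem \ref{thm:main}, the field $V$ is the strong $L^2$-limit of the fields $V_p$ with the same normal trace. By Lemma \ref{lem:Sobolev} below, $|V_p|$ is bounded in $W_\loc^{1, 2}(\Omega)$ and $\nabla |V_p| \wedge V_p \to 0$ in $L_\loc^1(\Omega)$. Passing to the limit, we obtain \eqref{eqn:Sobolev} and $\nabla |V| \wedge V = 0$.

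In $U$, set $F = V/|V| = e^w V$. Then $\nabla w$ is parallel to $F$, and $\div F = F \cdot \nabla w$ because $\div V = 0$. Under the sign condition, either $F$ or $-F$ has the properties required for a weak solution of \eqref{eqn:imcf}.
\end{proof}

\section{Some estimates for $q$-harmonic functions} \label{sct:estimates}

In this section $p \ge 2$ and $q = p/(p - 1)$. Recall that $q$-harmonic functions are of class $C^1$ and are smooth where the gradient does not vanish \cite{Lewis}. The first estimate is a standard one, except for the small power and the uniformity in $p$.

\begin{lemma} \label{lem:sup}
Let $B' \Subset B$ be concentric balls. There exists a constant $C$, independent of $p$, such that every $q$-harmonic function $v \in W^{1, q}(B)$ satisfies
\[
\sup_{B'} v_+^{2/p} \le C \bigl\|v_+^{2/p}\bigr\|_{L^2(B)} \quad \text{and} \quad \|\nabla v\|_{L^q(B')} \le C \osc_B v.
\]
\end{lemma}

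\begin{proof}
Let $\eta \in C_0^\infty(B)$ with $\eta \ge 0$, let $\gamma \ge q - 1$, and set $z = v_+ + \delta$ for $\delta > 0$. Testing the equation with $\eta^q (z^\gamma - \delta^\gamma)$, we obtain
\[
\gamma \int_B \eta^q z^{\gamma - 1} |\nabla z|^q \, dx \le q \int_B \eta^{q - 1} z^\gamma |\nabla z|^{q - 1} |\nabla \eta| \, dx.
\]
Let $\kappa = (\gamma + q - 1)/q$. By H\"older's inequality,
\[
\|\eta \nabla z^\kappa\|_{L^q} \le \frac{q\kappa}{\gamma} \|z^\kappa \nabla \eta\|_{L^q} \le 2 \|z^\kappa \nabla \eta\|_{L^q}.
\]
The condition $\gamma \ge q - 1$ is equivalent to $\kappa \ge 2/p$. Letting $\delta \to 0$, we get the same inequality for $v_+$. The case $\kappa = 1$, applied to $v - \inf_B v$, gives the second claim.

Now set $\psi = v_+^{2/p}$ and $\theta = n/(n - 1)$. The Sobolev inequality in $W_0^{1, 1}(B)$, applied to $|h|^q$, gives $\|h\|_{L^{\theta q}} \le C \|\nabla h\|_{L^q}$ for $h \in W_0^{1, q}(B)$, with $C$ independent of $q \in (1, 2]$. Hence
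\[
\|\eta \psi^m\|_{L^{\theta q}} \le 3C \|\psi^m \nabla \eta\|_{L^q}
\]
for all $m \ge 1$. We iterate this with $m = \theta^i$ for $i = 0, 1, \dotsc$, using balls that shrink to $B'$ and cut-off functions with $|\nabla \eta| \le C2^i$. Since $\prod_i (C2^i)^{\theta^{-i}}$ converges, this gives $\sup_{B'} \psi \le C \|\psi\|_{L^q(B)} \le C \|\psi\|_{L^2(B)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:approximation}]
Let $L$ be the $L^\infty$-norm of some field in $\V_g$. Then $\fint_\Omega |V_p|^m \, dx \le L^m$ for $1 \le m \le p$. It follows that $|V| \le L$ and $V \in \V_g$.

Let $B'$, $B$, and $t$ be as in the definition of generating fronts, and choose a concentric ball $B''$ with $B' \Subset B'' \Subset B$. We pass to a subsequence and drop the index $k$. Then there is $t_1 > t$ such that $\int_{B'} |V_p|^p \, dx \ge |B'| t_1^p$. Consider the functions $v_p$ from \eqref{eqn:conjugate}. As $|\nabla v_p|^q = |V_p|^p$, Lemma \ref{lem:sup} implies that
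\begin{equation} \label{eqn:oscillation}
\osc_{B''} v_p \ge c t_1^{p - 1}.
\end{equation}
Here and below, the constants $c, C > 0$ do not depend on $p$.

Fix $\epsilon \in (0, |B|/2)$. Choose $\alpha_p \le \beta_p$ such that
\[
|B \cap \{v_p < \alpha_p\}| \le \epsilon \le |B \cap \{v_p \le \alpha_p\}|, \qquad |B \cap \{v_p > \beta_p\}| \le \epsilon \le |B \cap \{v_p \ge \beta_p\}|.
\]
Let $\psi = (v_p - \beta_p)_+^{2/p}$. This function vanishes on at least half of $B$. By the Poincar\'e inequality,
\[
\int_B \psi^{p/2} \, dx \le C \int_B |\nabla v_p| \, dx \le C L^{p - 1}.
\]
Hence $\|\psi\|_{L^4(B)} \le C$ for $p \ge 8$, with $C$ independent of $\epsilon$ as well. Lemma \ref{lem:sup} and H\"older's inequality give $\sup_{B''} \psi \le C\epsilon^{1/4}$. We choose $\epsilon$ so small that the right-hand side is at most $t^2$. Then $v_p \le \beta_p + t^p$ in $B''$, and similarly $v_p \ge \alpha_p - t^p$. By \eqref{eqn:oscillation}, we have $\beta_p - \alpha_p \ge ct_1^{p - 1} - 2t^p$. Therefore,
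\[
\delta_p = \frac{t^p}{\beta_p - \alpha_p} \to 0.
\]

Now define, in all of $\Omega$,
\[
f_p = \min\left\{1, \frac{(v_p - \alpha_p)_+}{\beta_p - \alpha_p}\right\}.
\]
Where $|V_p| < t$, we have $t |\nabla f_p| \le \delta_p$. So for any non-decreasing $h \in C^1([0, 1])$,
\begin{equation} \label{eqn:approximate-front}
\div(h(f_p) V_p) = |V_p| |\nabla h(f_p)| \ge t |\nabla h(f_p)| - \delta_p \sup h'.
\end{equation}
By \eqref{eqn:flux}, which extends to $f \in W^{1, q}(\Omega)$, we know that $\int_\Omega V_p \cdot \nabla f_p \, dx \le \|g\|_{L^1(\partial \Omega)}$. Thus \eqref{eqn:approximate-front} for $h(s) = s$ bounds $f_p$ in $W^{1, 1}(\Omega)$. We may assume that $f_p \to f$ in $L^2(\Omega)$, and then
\[
\div(h(f) V) \ge t |Dh(f)|.
\]
Letting $h$ tend to the characteristic function of $(\frac{1}{2}, 1]$, we see that $E = \{f > \frac{1}{2}\}$ is a $t$-front of $V$. By the choice of $\alpha_p$ and $\beta_p$, both $B \cap E$ and $B \setminus E$ have measure at least $\epsilon$. Hence $\partial E$ meets $B$.
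\end{proof}

The next lemma was used for Theorem \ref{thm:imcf}. For $n = 2$, the quantity $\tr (DV_p)^2$ in its proof is a multiple of the Hessian determinant on which the estimate of \cite{KZZ} is based.

\begin{lemma} \label{lem:Sobolev}
Let $\nabla^\top |V_p|$ denote the component of $\nabla |V_p|$ orthogonal to $V_p$. For any $\zeta \in C_0^\infty(\Omega)$ with $\zeta \ge 0$,
\[
\int_\Omega \zeta \left(\bigl|\nabla |V_p|\bigr|^2 + (2p - 3) \bigl|\nabla^\top |V_p|\bigr|^2\right) dx \le \int_\Omega D^2 \zeta(V_p, V_p) \, dx.
\]
\end{lemma}

\begin{proof}
For a $q$-harmonic function $v$, the field $|\nabla v|^{q - 2} \nabla v$ belongs to $W_\loc^{1, 2}$ \cite{CM}. Thus $V_p \in W_\loc^{1, 2}(\Omega; \R^n)$. As it is divergence free, mollification and two integrations by parts give
\[
\int_\Omega \zeta \tr (DV_p)^2 \, dx = \int_\Omega D^2 \zeta(V_p, V_p) \, dx.
\]
Almost everywhere in $\{V_p = 0\}$, we have $DV_p = 0$ and $\nabla |V_p| = 0$. Near any other point, write $V_p = \varrho \nu$ with $\varrho = |V_p|$, and choose coordinates with $\nu = e_n$ at the point. The matrix $D(\varrho^{p - 1} \nu) = D^2 v_p$ is symmetric. So for $i, j < n$, we have $\partial_i \nu_j = \partial_j \nu_i$ and $\varrho \partial_n \nu_i = (p - 1) \partial_i \varrho$ there. Hence
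\[
\tr (DV_p)^2 = (\partial_n \varrho)^2 + 2(p - 1) \sum_{i < n} (\partial_i \varrho)^2 + \varrho^2 \sum_{i, j < n} (\partial_i \nu_j)^2,
\]
and the claim follows.
\end{proof}

\section{Proof of Proposition \ref{prp:comparison}} \label{sct:comparison}

Let $V$, $V'$, $\lambda$, and $\mu$ be as in the proposition. Set $W = V - V' \in \V_0$ and $L = \sup_\Omega \mu$.

Consider an open ball $B \Subset \Omega$ such that $s = \sup_B \mu > \lambda$. For $t \ge s$ and $X \in \{\pm V, \pm V'\}$, let $E_t(X)$ be the largest $t$-front of $X$ that is disjoint from $B$. It exists: the empty set is such a front, there is one of maximal volume by Lemma \ref{lem:fronts}\ref{itm:compact}, and that one contains all the others by Lemma \ref{lem:fronts}\ref{itm:lattice}. The sets $E_t(X)$ decrease in $t$, and they are empty for $t > L$ because $\Omega$ is connected. Define
\[
P_t = E_t(V) \cup E_t(-V') \quad \text{and} \quad N_t = E_t(-V) \cup E_t(V').
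\]
We claim that
\begin{equation} \label{eqn:cover}
\{\mu \ge t\} \subseteq P_t \cup N_t \quad \text{for all } t > s.
\end{equation}
Indeed, a point with $\mu(x) \ge t$ lies on the boundary of a $t$-front of $V$ or $V'$. This boundary is contained in $\{\mu \ge t\}$, so it misses $B$. Thus either the front or its complement is disjoint from $B$, and \eqref{eqn:cover} follows.

The following lemma is the main step.

\begin{lemma} \label{lem:flux}
Let $E$ be any $s$-front of $V$, and let $P = P_s \cup E$. Then
\[
\div(\chi_P W) \le 0 \quad \text{in } \Omega \setminus N_s.
\]
\end{lemma}

\begin{proof}
Let $\epsilon \in (0, 1)$ and $t_k = s + k\epsilon$ for $k = 0, 1, \dotsc$. Set $P^0 = P$ and $P^k = P_{t_k}$ for $k \ge 1$, and set $N^k = N_{t_k}$ for $k \ge 0$. Both sequences decrease. Each $P^k$ is the union of a $t_k$-front of $V$ and one of $-V'$, and each $N^k$ is the union of a $t_k$-front of $-V$ and one of $V'$. We call these the \emph{constituent} fronts. At most $4(L/\epsilon + 1)$ of them are non-empty. By Lemma \ref{lem:fronts}\ref{itm:perimeter}, each has perimeter at most $C$, where $C$ now denotes constants depending only on $\Omega$, $L$, and $s$.

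Define
\[
a(x) = \max\set{k}{x \in P^k} \quad \text{and} \quad b(x) = \max\set{k}{x \in N^k},
\]
with $\max \emptyset = -\infty$. For integers $j \ge 0$, let
\[
G_j = \set{x \in \Omega}{a(x) > b(x) + j}.
\]
These sets have finite perimeter. They are contained in $P$ and coincide with $P$ in the open set $\Omega \setminus N_s$.

\emph{Step 1.} We show that
\begin{equation} \label{eqn:lower}
W \cdot \nu_{G_j} \ge -(j + 1) \epsilon
\end{equation}
at $\Ha^{n - 1}$-almost every point $x \in \partial^* G_j$.

Write $\nu = \nu_{G_j}(x)$. After discarding a null set, we may assume the following. The normal traces of $V$ and $V'$ at $x$ are bounded by $\mu(x)$ in absolute value. If $F$ is a constituent front with $x \in \partial F$, then $x \in \partial^* F$ and $\nu_F(x) = \pm \nu$, the normal traces on $\partial^* F$ and $\partial^* G_j$ agree up to this sign, and the defining inequality of $F$ holds at $x$.

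The functions $a$ and $b$ then have approximate limits $a^+, b^+$ at $x$ on the side that $\nu$ points to, and $a^-, b^-$ on the other side. They satisfy
\[
a^+ > b^+ + j \quad \text{and} \quad a^- \le b^- + j.
\]
Let $K \ge 0$ be the largest of the four values. A constituent front containing $x$ has density $1$ on at least one of the two sides. Hence $x \notin P^{K + 1} \cup N^{K + 1}$, and \eqref{eqn:cover} gives
\begin{equation} \label{eqn:mu}
\mu(x) < t_{K + 1}.
\end{equation}

We claim that there is an integer $k \ge \max\{K - j, 0\}$ such that
\begin{equation} \label{eqn:alternative}
a^+ = k > a^- \quad \text{or} \quad b^- = k > b^+.
\end{equation}
If $a^- = K$, then $b^- \ge K - j \ge a^+ - j > b^+$, and we take $k = b^-$. If $b^- = K$, then $b^- \ge a^+ > b^+$, and we take $k = K$. Otherwise $a^+ = K > a^-$, and again we take $k = K$.

In the first case of \eqref{eqn:alternative}, one of the two fronts forming $P^k$ has inner normal $\nu$ at $x$. In the second case, one of the two fronts forming $N^k$ has inner normal $-\nu$. Either way, we have $V \cdot \nu \ge t_k$ or $-V' \cdot \nu \ge t_k$. Together with \eqref{eqn:mu}, this implies that
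\[
W \cdot \nu \ge t_k - \mu(x) \ge t_k - t_{K + 1} \ge -(j + 1) \epsilon.
\]

\emph{Step 2.} We now choose $j$. Let $\Gamma$ be the union of the boundaries of the four fronts forming $P^0$ and $N^0$. Then $\Ha^{n - 1}(\Gamma) \le C$. Set $h_j = \Ha^{n - 1}(\partial^* G_j \setminus \Gamma)$.

A point $x \in \partial^* G_j \setminus \Gamma$ is interior to both $P^0$ and $N^0$. So for almost every such point, the four limits above are finite, and
\[
a^- - b^- \le j < a^+ - b^+.
\]
Consequently, the number of indices $j$ with $x \in \partial^* G_j \setminus \Gamma$ is at most $|a^+ - a^-| + |b^+ - b^-|$. This is in turn at most the number of constituent fronts, counted with their indices, that have $x$ on their boundary. Integrating, we obtain
\[
\sum_{j = 0}^\infty h_j \le \frac{C}{\epsilon}.
\]
Let $J \ge 2$ be an integer. Since $\sum_{j = 0}^{J - 1} (j + 1)^{-1} \ge \log J$, there exists $j < J$ with
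\[
(j + 1) h_j \le \frac{C}{\epsilon \log J}.
\]

By \eqref{eqn:Green}, the total flux of $W$ through $\partial^* G_j$ vanishes. So its positive and negative parts are equal, and \eqref{eqn:lower} implies that
\[
\begin{split}
\int_{\partial^* P \setminus N_s} (W \cdot \nu_P)_+ \, d\Ha^{n - 1} & \le \int_{\partial^* G_j} (W \cdot \nu_{G_j})_+ \, d\Ha^{n - 1} \\
& \le (j + 1) \epsilon \left(\Ha^{n - 1}(\Gamma) + h_j\right) \le CJ\epsilon + \frac{C}{\log J}.
\end{split}
\]
The left-hand side does not depend on $\epsilon$ or $J$. We first let $\epsilon \to 0$ and then $J \to \infty$.
\end{proof}

Suppose now that Proposition \ref{prp:comparison} is false. Then there is a common Lebesgue point $x_0$ of $V$ and $V'$ such that $\mu_0 = \mu(x_0) > \lambda$ and such that the vectors $\xi = V(x_0)$ and $\xi' = V'(x_0)$ differ. Note that $|\xi|, |\xi'| \le \mu_0$. Setting $\eta = \xi - \xi'$, we therefore have
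\begin{equation} \label{eqn:transversal}
\eta \cdot \xi > 0 \text{ if } |\xi| = \mu_0, \qquad \eta \cdot \xi' < 0 \text{ if } |\xi'| = \mu_0.
\end{equation}

We apply the above construction to $B = B_r(x_0)$ for small $r$. By upper semicontinuity, the numbers $s_r = \sup_{B_r(x_0)} \mu$ decrease to $\mu_0$ as $r \searrow 0$, and there are points $y_r \in \overline{B_r(x_0)}$ with $\mu(y_r) \ge s_r$. Each $y_r$ lies on the boundary of an $s_r$-front of $V$ or $V'$. Passing to the complement if necessary, we find an $s_r$-front $E^r$ of one of the fields $\pm V, \pm V'$ with
\[
y_r \in \partial E^r \quad \text{and} \quad |E^r \cap B_r(x_0)| \le \tfrac{1}{2} |B_r(x_0)|.
\]
The hypotheses are preserved if we exchange $V$ and $V'$ or change both signs. So we may assume that $E^r$ is a front of $V$ along a sequence $r \to 0$. We use Lemma \ref{lem:flux} with $E = E^r$.

Rescale by $x \mapsto (x - x_0)/r$. The fields converge in $L_\loc^1(\R^n)$ to the constants $\xi$ and $\xi'$. By Lemma \ref{lem:fronts}\ref{itm:compact}, along a subsequence, the rescaled sets $E^r$ and $E_{s_r}(X)$ converge to $\mu_0$-fronts of the corresponding constant fields. These are described by Lemma \ref{lem:fronts}\ref{itm:constant}. The limit of $E^r$ has a boundary point in $\overline{B_1(0)}$ and covers at most half of $B_1(0)$. It is thus a half-space that does not have $0$ in its interior. Each of the other four limits is empty or a half-space disjoint from $B_1(0)$.

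In view of \eqref{eqn:transversal}, the limit $P_\infty$ of $P_{s_r} \cup E^r$ is a non-empty finite union of half-spaces
\[
\set{x}{x \cdot \nu_i \ge c_i} \quad \text{with } c_i \ge 0 \text{ and } \eta \cdot \nu_i > 0.
\]
The limit $N_\infty$ of $N_{s_r}$ is a finite, possibly empty union of half-spaces $\set{x}{x \cdot \nu \ge c}$ with $c \ge 1$ and $\eta \cdot \nu < 0$. So the ray $\set{\tau \eta}{\tau \ge 0}$ avoids $N_\infty$, and it has a first point $z$ in $P_\infty$.

A small closed ball about $z$ is disjoint from $N_\infty$, and therefore from the rescaled sets $N_{s_r}$ for small $r$. Passing to the limit in Lemma \ref{lem:flux}, we find that $\eta \cdot D\chi_{P_\infty} \le 0$ in the interior of this ball. But for every $\tau > 0$, the point $z + \tau \eta$ is interior to $P_\infty$ and $z - \tau \eta$ is exterior. This contradiction proves Proposition \ref{prp:comparison}.

\section{Minimisers are weak solutions} \label{sct:minimisers}

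It remains to prove Proposition \ref{prp:minimisers}. For tight fields, we use the duality between flows and cuts (compare \cite{Strang}). For continuous absolute minimisers, we use an alternative between closed curves in a cone field and transverse hypersurfaces, in the spirit of Sullivan \cite{Sullivan}.

\begin{proof}[Proof of Proposition \ref{prp:minimisers} for tight fields]
Let $V \in \V_g$ be tight. Let $B \Subset \Omega$ be a ball and $0 < t < \|V\|_{L^\infty(B)}$. By Lemma \ref{lem:fronts}\ref{itm:compact}, it suffices to find a $t$-front whose boundary meets $\overline{B}$. For a set $F$ of finite perimeter in $\Omega$, consider the measure
\[
\delta_F = (t - V \cdot \nu_F)_+ \, \Ha^{n - 1} \restr \partial^* F,
\]
so that
\begin{equation} \label{eqn:deficit}
\div(\chi_F V) \ge t |D\chi_F| - \delta_F.
\end{equation}

Assume first that there exists $\epsilon \in (0, t)$ with $\delta_F(\Omega) \ge \epsilon |D\chi_F|(B)$ for all $F$. Let $f \in C^\infty(\overline{\Omega})$. For almost every $c$, the normal trace of $V$ on $\partial^* \{f > c\}$ is the pointwise product $V \cdot \nabla f/|\nabla f|$ \cite{Anzellotti}. Setting $\omega = \max\{|V|, t\}$, we obtain from the coarea formula that
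\[
\int_\Omega (\omega |\nabla f| - V \cdot \nabla f) \, dx \ge \int_\Omega (t |\nabla f| - V \cdot \nabla f)_+ \, dx \ge \epsilon \int_B |\nabla f| \, dx.
\]
Thus the functional $\nabla f \mapsto \int_\Omega V \cdot \nabla f \, dx$ has norm at most $1$ on a subspace of $L^1(\Omega; \R^n)$ with the weight $\omega - \epsilon \chi_B$. The Hahn--Banach theorem gives $V' \in \V_g$ with $|V'| \le \omega - \epsilon \chi_B$. This field differs from $V$ in $B \cap \{|V| > t\}$, a set of positive measure, which contradicts tightness.

Hence there are sets $F_k$ with
\[
\delta_{F_k}(\Omega) < \frac{1}{k} |D\chi_{F_k}|(B).
\]
By \eqref{eqn:Green} and \eqref{eqn:deficit}, we have $(t - \frac{1}{k}) |D\chi_{F_k}|(\Omega) \le \|g\|_{L^1(\partial \Omega)}$. So the perimeters are bounded and $\delta_{F_k}(\Omega) \to 0$. A subsequence converges in $L^1(\Omega)$ to a set $F$, which is a $t$-front by \eqref{eqn:deficit}.

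We must show that $\partial F$ meets $\overline{B}$. Let $r_0 = \frac{1}{2} \dist(B, \partial \Omega)$. Let $Z_k$ be the set of all $x \in B$ such that
\[
\delta_{F_k}\bigl(\overline{B_r(x)}\bigr) > \frac{t}{2} |D\chi_{F_k}|\bigl(\overline{B_r(x)}\bigr)
\]
for some $r \in (0, r_0]$. By the Besicovitch covering theorem,
\[
|D\chi_{F_k}|(Z_k) \le \frac{C(n)}{t} \delta_{F_k}(\Omega) < |D\chi_{F_k}|(B)
\]
for large $k$. So there exists $x_k \in (\partial^* F_k \cap B) \setminus Z_k$. For the balls about $x_k$ of radius at most $r_0$, inequality \eqref{eqn:quasiminimal} holds for $F_k$ and for its complement, with $t/2$ in place of $t$. The density estimates of Lemma \ref{lem:fronts}\ref{itm:density} follow for these balls, with a constant independent of $k$. Any accumulation point of $(x_k)$ therefore belongs to $\partial F \cap \overline{B}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:minimisers} for continuous absolute minimisers]
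Let $x_0 \in \Omega$ and $0 < t < |V(x_0)| = \rho_V(x_0)$. It suffices to find a $t$-front with $x_0$ on its boundary. We call a piecewise $C^1$-curve $\gamma \colon [0, T] \to \Omega$, with $T > 0$, \emph{admissible} if $\sup |\gamma' + V \circ \gamma| < t$. Let $R^+$ be the set of end points of admissible curves starting at $x_0$, and let $R^-$ be the set of starting points of admissible curves ending at $x_0$. Both sets are open, and $x_0 \mp \tau V(x_0) \in R^\pm$ for small $\tau > 0$.

We claim that $R^+ \cap R^- = \emptyset$. Otherwise there is a closed admissible curve through $x_0$. We mollify it and, using that $n \ge 3$, perturb it slightly in $C^1$. This gives a smooth admissible embedding $\gamma$ of a circle, on which $|V| > t$ somewhere. Choose smooth vector fields $Y_1, \dotsc, Y_{n - 1}$ along $\gamma$ with $\det(\gamma', Y_1, \dotsc, Y_{n - 1}) = 1$. For small $\delta > 0$, the map
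\[
\Phi(\tau, y) = \gamma(\tau) + \sum_{i = 1}^{n - 1} y_i Y_i(\tau), \qquad |y| < \delta,
\]
is a diffeomorphism onto a solid torus $U \Subset \Omega$. Set $W = (\partial_\tau \Phi/\det D\Phi) \circ \Phi^{-1}$ in $U$ and $W = 0$ elsewhere. Then
\[
\int_\Omega W \cdot \nabla f \, dx = \iint \partial_\tau (f \circ \Phi) \, d\tau \, dy = 0
\]
for all smooth $f$, so $W \in \V_0$. As $W \circ \gamma = \gamma'$, we have $\|V + W\|_{L^\infty(U)} < t < \|V\|_{L^\infty(U)}$ if $\delta$ is small enough. This is impossible for an absolute minimiser, and the claim follows.

Now fix $\eta \in \R^n$. Line segments with velocity $\eta$ are admissible in the open set $\{|\eta + V| < t\}$. Hence $\eta \cdot D\chi_{R^+} \ge 0$ there, in the sense of distributions. Near any given point, this applies to $n$ linearly independent vectors $\eta$, so $R^+$ has locally finite perimeter. Using a countable dense set of vectors $\eta$, we find that at $|D\chi_{R^+}|$-almost every point,
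\[
(z - V) \cdot \nu_{R^+} \ge 0 \quad \text{for all } z \in B_t(0).
\]
That is, $-V \cdot \nu_{R^+} \ge t$. For a continuous field, the normal trace is the pointwise product. Therefore $\Omega \setminus R^+$ is a $t$-front of $V$. Every neighbourhood of $x_0$ meets both of the disjoint open sets $R^+$ and $R^-$, so $x_0$ lies on its boundary.
\end{proof}

\end{document}
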